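\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Conservation of mass for generalized KdV equations]
{A counterexample to conservation of mass \\
for continuous solutions \\ of generalized KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the periodic equation $u_t+u_{xxx}+f(u)_x=0$ has
continuous solutions which do not conserve the $L^2$-norm whenever
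$f$ is analytic and is not a polynomial of degree at most three.
For $f(u)=u^4$, there are nonzero continuous solutions with compact
support in time.
\end{abstract}

\maketitle

\section{Introduction}\label{section1}

In the 1990's, Scheffer \cite{Scheffer} and Shnirelman \cite{Shnirelman}
discovered that the Euler equations have nonzero weak solutions with
compact support in time.
De Lellis and Sz\'ekelyhidi \cite{DS} later showed by convex integration
that even a continuous solution can follow a prescribed energy profile.
The reason is that a rough solution can exchange energy with
infinitely high frequencies.

We ask whether this can happen for real solutions of the generalized
Korteweg--de Vries equation
\begin{equation}\label{eq}
\partial_tu+\partial_x^3u+\partial_xf(u)=0,
\qquad x\in\T=\R/2\pi\Z,
\end{equation}
whose smooth solutions conserve the mass $\frac1{2\pi}\int_\T u^2\,dx$.
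The known results point the other way.
For $f(u)=u^2$, Babin, Ilyin and Titi \cite{BIT} proved unconditional
uniqueness in $L^2(\T)$, and Chapouto, Killip and Vi\c san \cite{CKV}
proved that bounded solutions on the line are unique.
For $f(u)=u^p$, Colliander, Keel, Staffilani, Takaoka and Tao
\cite{CKSTT} obtained local well-posedness in $H^s(\T)$ with $s\ge1/2$,
and Molinet and Tanaka \cite{MT} obtained unconditional uniqueness for
$s>1/2$.
Anomalous periodic solutions were constructed by Christ \cite{Christ} for
$p=2$, and recently by Gismondi, Ma, Pathak and Radu \cite{GMPR} for
general powers.
These are so singular that the nonlinear term needs a special definition,
and the scheme of \cite{GMPR} works only as long as $u^p\notin C_tL^1_x$.
The obstacle is that the dispersive term is too large for the usual
building blocks of convex integration
(see Peng \cite{Peng} for the Schr\"odinger equation).
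As far as we know, it has been open whether a solution of \eqref{eq} for
which $f(u)$ is an integrable function can change its mass, or can start
from zero.
We answer this within the Wiener algebra $A(\T)\subset C(\T)$ of
absolutely convergent Fourier series:

\begin{thm}\label{1.1}
Let $f:\R\to\R$ be real analytic and $T>0$.
All solutions of \eqref{eq} in $C([0,T];A(\T))$ conserve the mass if and
only if $f$ is a polynomial of degree at most three.
If $f(u)=u^4$, then every nonnegative $E\in C_0^\infty(\R)$ is the mass
of a solution in $C(\R;A(\T))$.
\end{thm}

Thus the conservation law survives exactly for the linear and the
completely integrable equations (KdV, modified KdV and Gardner).
We shall also see that, for $f(u)=u^4$, every smooth initial datum has
infinitely many continuous solutions.
We obtain no H\"older or positive Sobolev regularity for these solutions,
and make no claim about the thresholds in those scales.

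\section{Main Result}\label{section2}

For a function $v$ on $\T$, we write
\[
\av v=\frac1{2\pi}\int_\T v\,dx,\qquad
\widehat v(\xi)=\av{v\,e^{-i\xi x}},\qquad
\|v\|=\sum_{\xi\in\Z}|\widehat v(\xi)|.
\]
The space $A(\T)$ of all $v$ with $\|v\|<\infty$ is a Banach algebra.
We use the same norm on tori of higher dimension.
If a function also depends on $t$, these quantities are taken at each
fixed $t$.
By a solution on $[0,T]$ we mean a real $u\in C([0,T];A(\T))$ which
satisfies \eqref{eq} in the sense of distributions.

We next describe the waves from which the counterexample is built.
Let $L,\eta,D$ be positive integers, $\theta\in\R$, and let
$a(t)\ge0$, $y_1(t),\dots,y_L(t)$ be smooth real functions.
For $1\le j\le L$ and a large parameter $X$, we take
\begin{equation}\label{freq}
\sigma_j=(D+j)\eta,\qquad N_j\in\frac{\sigma_j}2+\Z,\qquad
N_j-\frac X{\sqrt{D+j}}\to0\quad(X\to\infty).
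\end{equation}
We define
\begin{equation}\label{wave}
W(t,\Theta,\beta)=\sum_{j=1}^L4a(t)\cos\Theta_j\cos\beta_j,
\qquad \Theta,\beta\in\T^L,
\end{equation}
and denote by $w=\sum_jw_j$ the function of $(t,x)$ given by the
substitution
\begin{equation}\label{phase}
\Theta_j=N_j(x-y_j(t))+\Big(N_j^3+\frac34N_j\sigma_j^2\Big)t,\qquad
\beta_j=\frac12\big(\sigma_jx+3\eta X^2t+j\theta\big).
\end{equation}
Each $w_j$ is a pair of waves with the integer frequencies
$N_j\pm\sigma_j/2$, and all the pairs beat with the same time frequency
$3\eta X^2$.
Hence $w^4$ has a slowly varying part.
It contains $24a^4K_L(\eta x+\theta)$, where
\[
K_L(\zeta)=\Big|\sum_{j=1}^Le^{ij\zeta}\Big|^2-L
=2\sum_{n=1}^{L-1}(L-n)\cos n\zeta .
\]
The wave therefore acts on the frequency $\eta$ with strength $La^4$.
The reaction of that frequency on the wave, apart from a shift of phases,
cancels except at $j=1$ and $j=L$.
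This gain of a factor $L$ makes our iteration converge.

Several ingredients are known.
The iteration through a relaxed equation with a prescribed gap of energy
follows \cite{DS}, and the removal of an error by an interaction of much
higher frequencies appears in \cite{Christ}.
A resonance of one low frequency with two high pairs is used in
\cite[Section 2]{CKSTT}.
Sugimoto and Tomita \cite{ST} pair many separated wave packets with
matching modulations, so that the products add up at one frequency.
The fast switching in Lemma \ref{3.4} comes from control theory
(see \cite{AS}), and its corrector is of the kind used by Cheskidov and
Luo \cite{CL}.
Part (1) below is an integration by parts in time as in \cite{BIT}.

\medskip
Theorem \ref{1.1} is contained in the following statement.

\begin{thm}\label{2.1}
Let $f:\R\to\R$ be real analytic.
\begin{enumerate}
\item
If $f$ is a polynomial of degree at most three, then $\av{u(t)^2}$ is
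constant for every solution $u$.
\item
Let $\varphi\in C^\infty(\T)$ be real and
$f^{(4)}(\varphi(x))\neq0$ for all $x$.
Then there exist $T,E_0>0$ such that, for every smooth
$E:\R\to[0,E_0]$ supported in $[0,T]$, there is a solution $u$ on
$[0,T]$ with
\[
u(0)=\varphi,\qquad \av{u(t)^2}=\av{\varphi^2}+E(t).
\]
If $\varphi$ is constant, then $T$ is arbitrary, $E_0$ does not depend
on $T$, and $u(t)=\varphi$ whenever $E(t)=0$.
\end{enumerate}
\end{thm}

Indeed, if $f$ is not as in (1), then (2) applies to some constant
$\varphi$.
If $f(u)=u^4$, it applies to every smooth $\varphi$.
For $\varphi=0$ the solution extends by zero to all times, and the scaling
$u\mapsto k^{2/3}u(k^3t,kx)$ with a large integer $k$ removes the
restriction $E\le E_0$.
The rest of the paper is devoted to Theorem \ref{2.1}.

\section{Proof}\label{section3}

Until Lemma \ref{3.6}, we fix $f$ and $\varphi$ as in
Theorem \ref{2.1} (2).
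We shall choose first a large integer $J$ and then a small $E_0\le1$.
Constants $C$ depend only on $f$ and $\varphi$, while $C_J$ and the
constants in $O_J(\cdot)$ may also depend on $J$.
The $O$-symbols for functions refer to the norm $\|\cdot\|$.

By analyticity,
$\|f^{(k)}(\varphi)\|\le C\|f^{(k)}(\varphi)\|_{C^1}\le C^{k+1}k!$,
and the derivatives of $1/f^{(4)}$ obey the same estimates.
Expanding in power series, we find $\rho>0$ such that the maps
$v\mapsto f^{(k)}(v)$ $(k\le10)$ and $v\mapsto1/f^{(4)}(v)$ are bounded
and Lipschitz on the set of real $v$ with $\|v-\varphi\|\le3\rho$.
The same constants serve when $v$ depends on further periodic variables.

We set
\[
F_{\mu,\kappa,S}(v)
=f(v)+\frac\mu2f''(v)+\frac{3\mu^2-\kappa+S}{24}f^{(4)}(v).
\]
This is, to fourth order, the mean of $f$ over a symmetric oscillation
around $v$ with second moment $\mu$ and fourth moment $3\mu^2-\kappa+S$.
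A \emph{relaxed solution} is a quintuple $(u,\mu,\kappa,S,Q)$ of smooth
real functions on $[0,T]\times\T$, with $\mu$ and $\kappa$ independent of
$x$, such that
\begin{equation}\label{relax}
(\partial_t+\partial_x^3)u+\partial_x\big(F_{\mu,\kappa,S}(u)+Q\big)=0 .
\end{equation}
We start from the relaxed solution
\begin{equation}\label{start}
(U,E,E^2/4,0,0),\qquad U(0)=\varphi .
\end{equation}
Since $\partial_x^3$ drops out of the $H^m$ energy estimates, the
classical energy method \cite{Kato} gives a smooth $U$, with an existence
time and an $H^4$-bound which are uniform in $0\le E\le1$.
We can therefore fix $T$, independent of $E$, so that
$\|U(t)-\varphi\|\le\rho$ on $[0,T]$.
We have $\av{U^2}=\av{\varphi^2}$.
If $\varphi$ is constant, then $U=\varphi$ and $T$ is arbitrary.

Let $I=\{t:E(t)>0\}$.
All our modifications take place on compact subsets of $I$.
In each of them, $o(1)$ stands for a function or an error bound which
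vanishes outside a compact subset of $I$ fixed beforehand, and whose norm
can be made arbitrarily small, uniformly in $t$, by the choice of the
parameters.
We denote the unit vectors of $\Z^L$ by $\bfe_j$.

\begin{lem}\label{3.1}
For each $L$, there are arbitrarily large $D$ such that the numbers
$\alpha_j=(D+j)^{-1/2}$, $1\le j\le L$, are linearly independent over
$\Q$ and
\begin{equation}\label{cube}
\Big(\sum_jn_j\alpha_j\Big)^3\neq\sum_jn_j\alpha_j^3
\qquad\text{for all }n\in\Z^L\setminus\{0,\pm\bfe_1,\dots,\pm\bfe_L\}.
\end{equation}
For such $D$ and any $\eta$, \eqref{freq} can be satisfied along a
sequence $X\to\infty$.
\end{lem}

\begin{proof}
Take distinct primes $p_1,\dots,p_L>L$, and solve
$D+j\equiv p_j\pmod{p_j^2}$ for all $j$.
Then $p_j$ divides $D+j$ exactly once and does not divide $D+k$ for
$k\ne j$.
So the $2^L$ products of distinct numbers $D+j$ have distinct squarefree
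parts, and the $2^L$ products of distinct $\alpha_j$ are linearly
independent over $\Q$ (\cite{Besicovitch}).
In the difference of the two sides of \eqref{cube}, the rational
coefficient of $\alpha_j$ is
\[
n_j\Big((n_j^2-1)\alpha_j^2+3\sum_{k\ne j}n_k^2\alpha_k^2\Big).
\]
If $n_j\ne0$, it vanishes only for $n=\pm\bfe_j$.
The last assertion is Kronecker's theorem.
\end{proof}

Consider a smooth real function with compact $t$-support in $I$ of the
form
\begin{equation}\label{series}
H(t,x,\Theta,\beta)=\sum_{s\in\Z}\
\sum_{\substack{n,l\in\Z^L\\ n\equiv l\ (\mathrm{mod}\ 2)}}
H_{s,n,l}(t)\,e^{i(sx+n\cdot\Theta+l\cdot\beta)} .
\end{equation}
We put $\ell=\sum_kl_k$, and call a term \emph{resonant} if either
\begin{enumerate}
\item[(R1)] $n=0$ and $\ell=0$, or
\item[(R2)] $n=\pm\bfe_j$, $|\ell|=1$ and
$2s+\eta\sum_kkl_k=\ell j\eta$ for some $j$.
\end{enumerate}
These conditions do not involve $D$ or $X$.
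Let $H^\flat(t,x)$ be the sum of the other terms after the substitution
\eqref{phase}.

\begin{lem}\label{3.2}
Let $H$, $a\in C_0^\infty(I)$ and $y_j$ be independent of $D$ and $X$.
If first $D$ and then $X$ are taken large as in Lemma \ref{3.1}, there is
a smooth real $z=o(1)$ such that
\[
(\partial_t+\partial_x^3)(w+z)
=-\partial_x\Big(\sum_jy_j'w_j+H^\flat+o(1)\Big).
\]
Both $o(1)$ terms are smooth and vanish outside the $t$-supports of $H$
and $a$.
\end{lem}

\begin{proof}
The series \eqref{series} converges absolutely and uniformly in $t$, so we
may keep only finitely many conjugate pairs of terms.
After the substitution, a term has the form $g(t)e^{i\phi}$ with
$\partial_x\phi=\Xi\in\Z$ and $\partial_t\phi=\Xi^3+\Delta-Y$, where
\begin{gather*}
\Xi=\sum_jn_jN_j+r,\qquad r=s+\frac12\sum_kl_k\sigma_k,\qquad
Y=\sum_jn_jN_jy_j',\\
\Delta=\sum_jn_j\Big(N_j^3+\frac34N_j\sigma_j^2\Big)
+\frac32\ell\eta X^2-\Xi^3 .
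\end{gather*}
If $\Delta\neq0$, then
\[
(\partial_t+\partial_x^3)\Big(-\frac\Xi\Delta\,ge^{i\phi}\Big)
+\partial_x(ge^{i\phi})
=\partial_x\Big(\frac{ig'+Yg}\Delta\,e^{i\phi}\Big).
\]
We let $z$ be the sum of the functions $-\Xi\Delta^{-1}ge^{i\phi}$ over
the nonresonant terms, and show that $(1+|\Xi|+|Y|)/|\Delta|$ is small for
each of them.
For fixed $D$, the numerator is $O(X)$.
If $n\notin\{0,\pm\bfe_1,\dots,\pm\bfe_L\}$, then $|\Delta|\sim X^3$ by
\eqref{cube}.
If $n=0$ and $\ell\neq0$, then $|\Delta|\sim X^2$.
By conjugation, only $n=\bfe_j$ remains.
Here $\ell$ is odd, and $\eta X^2=\sigma_jN_j^2+o(X)$ gives
\begin{equation}\label{mismatch}
\Delta=3N_j^2\Big(\frac{\ell\sigma_j}2-r\Big)
+3N_j\Big(\frac{\sigma_j^2}4-r^2\Big)+o(X).
\end{equation}
If $r\neq\ell\sigma_j/2$, then $|\Delta|\sim X^2$.
The equality $r=\ell\sigma_j/2$ is the last condition in (R2), so a
nonresonant term satisfying it has $|\ell|\ge3$.
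Then $|\Delta|\ge5N_j\sigma_j^2$ for large $X$, and the quotient is at
most $D^{-2}$ times a constant independent of $D$ and $X$.

Finally, $w_j$ consists of the terms $ae^{i(\Theta_j\pm\beta_j)}$ and
their conjugates.
For the former, $\Xi=N_j\pm\sigma_j/2$, $Y=N_jy_j'$, and $\Delta=o(X)$ by
\eqref{mismatch}.
Hence
\[
(\partial_t+\partial_x^3)(ae^{i\phi})
=\partial_x\Big(\frac{a(\Delta-Y)-ia'}\Xi\,e^{i\phi}\Big)
=-\partial_x\big(y_j'\,ae^{i\phi}+o(1)\big).\qedhere
\]
\end{proof}

The reaction mentioned in Section \ref{section2} is measured by
\[
\Gamma(v,\eta)=\sum_{n=1}^{J-1}n\,\big|\widehat{f'''(v)}(n\eta)\big| .
\]

\begin{lem}\label{3.3}
Let $E_0$ be small depending on $J$, and let $L\le J$ and
$0\le a\in C_0^\infty(I)$.
Let $(u,\mu,\kappa,S,Q)$ be a relaxed solution with
$S=S_0+24a^4K_L(\eta x+\theta)$, and assume that, on $\supp a$,
\[
\|u-\varphi\|\le2\rho,\qquad 4La^2\le\mu\le2E_0,\qquad
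|\kappa|+\|S_0\|\le\mu^2 .
\]
Then there is a relaxed solution
\[
(u^+,\ \mu-4La^2,\ \kappa-12La^4,\ S_0+S_1,\ Q+Q_1)
\]
which agrees with the given one outside $\supp a$, and has the following
properties on $\supp a$:
\begin{enumerate}
\item
$\|u^+-u\|\le4La+o(1)$ and $\av{(u^+)^2}=\av{u^2}+4La^2+o(1)$.
\item
$S_1$ has finitely many frequencies, all nonzero, and $S_1=0$ if $L=1$.
Moreover,
\[
\|S_1\|\le Ca^3\Gamma(u,\eta)+C_J\mu^{5/2},\qquad
\|Q_1\|\le C_J(\mu^3+\mu\|S_1\|)+o(1).
\]
\item
$\Gamma(u^+,\xi)\le Ca+C_J\mu+o(1)$ for every frequency $\xi$ of $S_1$.
\item
$\Gamma(u^+,\xi)\le\Gamma(u,\xi)+C_J\mu+o(1)$ for all $\xi$ in any finite
set given in advance.
\end{enumerate}
\end{lem}

\begin{proof}
Put $m=4La^2$, $F^+=F_{\mu-m,\kappa-12La^4,S_0}$, and
\[
G(t,x,\Theta,\beta)=F^+(u+W)-F^+(u).
\]
We have $\|W\|=4La\le2\sqrt{J\mu}<\rho$.
The function $G$ is $a$ times a smooth function.
It is even in each $\Theta_j$ and each $\beta_j$, and it is unchanged when
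$\pi$ is added to both $\Theta_j$ and $\beta_j$.
In particular it has the form \eqref{series}.
Write $\zeta=\eta x+\theta$.
The phases \eqref{phase} satisfy $\beta_j=\psi+j\zeta/2$ with $\psi$
independent of $j$.
Let $\calM$ be the operation of substituting $\beta_j=\psi+j\zeta/2$ and
taking the mean over $(\Theta,\psi)\in\T^{L+1}$.

We first consider the terms (R1) of $G$, whose sum is $\calM G$.
With $A_j=4a\cos\beta_j$, the $\Theta$-means of $W^2$ and $W^4$ are
\[
\frac12\sum_jA_j^2=4a^2\Big(L+\sum_j\cos2\beta_j\Big)
\quad\text{and}\quad
3\Big(\frac12\sum_jA_j^2\Big)^2-\frac38\sum_jA_j^4,
\]
and the odd powers have mean zero.
The $\psi$-means of $(\sum_j\cos2\beta_j)^2$ and $A_j^4$ are
$(K_L(\zeta)+L)/2$ and $96a^4$.
Hence
\[
\calM W^2=m,\qquad \calM W^4=3m^2+24a^4K_L(\zeta)-12La^4 .
\]
Since $3m^2+6m(\mu-m)+3(\mu-m)^2=3\mu^2$, Taylor's formula yields
\begin{equation}\label{low}
F^+(u)+\calM G=F_{\mu,\kappa,S}(u)+O_J(\mu^3).
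\end{equation}

We next consider the terms (R2).
Define smooth functions $\gamma_j(t)$ by
\[
a\gamma_j=\big\langle\calM\big[Ge^{-i(\Theta_j+\beta_j)}\big]\big\rangle .
\]
The resonant terms with $n=\bfe_j$ and $\ell=1$ add up to
$a\gamma_je^{i(\Theta_j+\beta_j)}$.
As $G$ is real and even in $\Theta_j$, all the terms (R2) add up to
$\sum_j4a\cos\Theta_j\re(\gamma_je^{i\beta_j})$.
We choose $y_j(t)=\int_0^t\re\gamma_j$, which does not depend on $D$ or
$X$.
The last sum then equals
\begin{equation}\label{high}
\sum_jy_j'w_j+R,\qquad
R=-\sum_j4a\,(\im\gamma_j)\cos\Theta_j\sin\beta_j .
\end{equation}
If $L=1$, then $\calM$ is the mean over $(\Theta_1,\beta_1)$, so that
$\gamma_1$ is real by evenness and $R=0$.
In general, we expand $G$ in powers of $W$.
The even powers do not contribute to $\gamma_j$, and the linear term
contributes a real number.
Up to $O_J(\mu^{5/2})$, there remains $f'''(u)W^3/6$.
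The coefficient of $e^{i\Theta_j}$ in $W^3$ is
$\frac38A_j^3+\frac34A_j\sum_{k\ne j}A_k^2$, and so
\[
\calM\big[W^3e^{-i(\Theta_j+\beta_j)}\big]
=(12L-3)a^3+6a^3\sum_{k\neq j}e^{i(k-j)\zeta}.
\]
It follows that
\[
a\im\gamma_j=a^3\im\sum_{k\ne j}
\widehat{f'''(u)}((j-k)\eta)\,e^{-i(j-k)\theta}+O_J(\mu^{5/2}).
\]
The summands with $k=j+n$ and $k=j-n$ are conjugate.
Their imaginary parts cancel unless exactly one of $j\pm n$ lies in
$[1,L]$, and this happens for at most $2n$ values of $j$.
Therefore
\begin{equation}\label{R}
\|R\|\le8a^3\Gamma(u,\eta)+C_J\mu^{5/2}.
\end{equation}

Now set
\[
H=G-\frac{f^{(5)}(u)}{f^{(4)}(u)}\,WR .
\]
The added function has no resonant terms.
Indeed, it contains only $n=\pm\bfe_j\pm\bfe_k$, and its part with $n=0$
is a combination of the functions $\sin2\beta_j$, for which $\ell=\pm2$.
Let $z$ be given by Lemma \ref{3.2}, and put $u^+=u+w+z$.
Let $S_1$ be $-24R$ times a long symmetric partial sum of the Fourier
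series of $1/f^{(4)}(u)$.
Then
\[
\frac{S_1}{24}f^{(4)}(u+w)
=-R-\frac{f^{(5)}(u)}{f^{(4)}(u)}\,wR+O_J(\mu\|R\|)+o(1).
\]
Combining this with \eqref{low} and \eqref{high}, we obtain
\[
F^+(u^+)+\frac{S_1}{24}f^{(4)}(u^+)
=F_{\mu,\kappa,S}(u)+\sum_jy_j'w_j+H^\flat+O_J(\mu^3+\mu\|R\|)+o(1),
\]
where the errors are smooth and vanish outside $\supp a$.
By Lemma \ref{3.2} and \eqref{relax}, we have a relaxed solution of the
required form.
Property (2) follows from \eqref{R} and $\|R\|\le C\|S_1\|+o(1)$.

For large $X$, the function $w$ is a sum of $4L$ distinct exponentials
whose coefficients have modulus $a$ and whose frequencies tend to
infinity.
This gives (1).
We also have
\[
f'''(u^+)=f'''(u)+f^{(4)}(u)w+O_J(\mu)+o(1),
\]
and each fixed Fourier coefficient of $f^{(4)}(u)w$ tends to zero, which
gives (4).
For (3), we may assume that $\xi-N_j$ is bounded as $X\to\infty$.
The coefficients of $f'''(u)$ at $n\xi$ then tend to zero.
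So do those of $f^{(4)}(u)w$ for $2\le n<J$, because
$n\alpha_j\neq\alpha_k$.
The coefficient of $f^{(4)}(u)w$ at $\xi$ has modulus at most
$a\|f^{(4)}(u)\|$.
\end{proof}

Let $I_0\subset I$ be compact.
We say that a relaxed solution is \emph{admissible on $I_0$} if it agrees
with \eqref{start} outside $I_0$, if $\mu>0$ on $I$, if $S$ has finitely
many frequencies, all nonzero, and if
\begin{gather}
\av{u^2}+\mu=\av{\varphi^2}+E,\qquad
0.245\,\mu^2\le\kappa\le0.38\,\mu^2,\label{A1}\\
\|S\|\le J^{-2}\mu^2,\qquad \|Q\|\le\mu^{14/5},\label{A2}\\
\Gamma(u(t),\xi)\le\mu(t)^{1/2}
\qquad\text{whenever }\widehat S(t,\xi)\ne0 .\label{A3}
\end{gather}
Admissibility persists when $I_0$ is enlarged, and \eqref{start} is
admissible on every $I_0$.
The next lemma reduces the errors to one kernel $K_J$ at each time.

\begin{lem}\label{3.4}
Let $(u,\mu,\kappa,S,Q)$ be admissible on $I_0$ with
$\|u-\varphi\|\le2\rho$, and let $\chi_0\in C_0^\infty(I)$ equal $1$ on
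$I_0$.
Then there is a relaxed solution
\[
\Big(u+o(1),\ \mu,\ \kappa_0,\
\sum_\nu24a_\nu^4K_J(\eta_\nu x+\theta_\nu),\ o(1)\Big)
\]
which agrees with \eqref{start} outside $\supp\chi_0$, and satisfies
$|\kappa_0-\kappa|\le C\mu^{14/5}$.
Here the sum is finite, the $a_\nu\ge0$ are smooth with disjoint supports
in $I_0$, and for each $\nu$ one of the following holds on $\supp a_\nu$:
\begin{enumerate}
\item[(a)] $a_\nu^4\le J^{-3}\mu^2$ and
$\Gamma(u,\eta_\nu)\le\mu^{1/2}$;
\item[(b)] $a_\nu^4\le C\mu^{14/5}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $P=24Q/f^{(4)}(u)$ and $\kappa_0=\kappa-\av P$, so that
$\|P\|\le C_0\mu^{14/5}$ with $C_0$ depending only on $f$ and $\varphi$.
If $P_0$ is a long symmetric partial sum of the Fourier series of
$P-\av P$, then
\[
F_{\mu,\kappa,S}(u)+Q=F_{\mu,\kappa_0,S+P_0}(u)+o(1).
\]
Every real trigonometric polynomial $v$ of mean zero can be written as
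\[
v=\sum_{\eta>0}\sum_\theta c_{\eta,\theta}K_J(\eta x+\theta),\qquad
c_{\eta,\theta}
=\frac{|\widehat v(\eta)|+\re(\widehat v(\eta)e^{-i\theta})}{J(J-1)}\ge0,
\]
where $\theta$ runs over $\{\pi k/J:0\le k<2J\}$.
This follows from the orthogonality of the $2J$-th roots of unity, as does
$\sum c_{\eta,\theta}=\|v\|/(J-1)$.
We apply it to $S$ and to $P_0$ separately, and get
$S+P_0=\sum_\nu c_\nu(t)K_J(\eta_\nu x+\theta_\nu)$ with continuous
$c_\nu\ge0$ supported in $I_0$.
Let $b_\nu=4J^{-2}\mu^2/(J-1)$ for the terms coming from $S$, and
$b_\nu=4C_0\mu^{14/5}$ for the others.
Then $\sum_\nu c_\nu/b_\nu\le1/2$ on $I$.

Divide $[0,T]$ into closed intervals of length $\delta$, and denote the
minima of $c_\nu,b_\nu$ on such an interval by
$\underline c_\nu,\underline b_\nu$.
For each $\nu$ with $\underline c_\nu>0$, we reserve a subinterval of
length $\delta\underline c_\nu/\underline b_\nu$.
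By uniform continuity on $I_0$, these subintervals can be taken disjoint
if $\delta$ is small.
Let $a_\nu\ge0$ be smooth and supported in its subintervals, with
$24a_\nu^4\le\underline b_\nu$ there, and with equality except on a set of
total measure at most $\delta$.
Then (a) or (b) holds, where \eqref{A3} is used for (a).
Moreover, $\int_0^t(c_\nu-24a_\nu^4)\to0$ uniformly as $\delta\to0$.

Consider the smooth function
\[
B=\frac{f^{(4)}(u)}{24}\sum_\nu(c_\nu-24a_\nu^4)K_J(\eta_\nu x+\theta_\nu).
\]
An integration by parts in $t$ shows that $Z=\int_0^tB$ tends to zero
uniformly, together with all its $x$-derivatives.
Hence $z=\chi_0\partial_xZ$ is $o(1)$, and
$(\partial_t+\partial_x^3)z=\partial_x(B+o(1))$.
Adding $z$ to $u$ gives the assertion.
\end{proof}

\begin{lem}\label{3.5}
We can choose $J$ and $E_0$, depending only on $f$ and $\varphi$, with the
following property.
If $(u,\mu,\kappa,S,Q)$ is admissible on $I_0$,
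$\|u-\varphi\|\le3\rho/2$ and $\mu\le2E_0$, then there is a relaxed
solution $(u^*,\mu^*,\kappa^*,S^*,Q^*)$, admissible on a compact set
containing $I_0$, such that
\[
\|u^*-u\|\le C_J\mu^{1/2}\ \text{ and }\ \mu^*\le2\mu
\ \text{ on }[0,T],\qquad
\mu^*\le\tfrac35\mu\ \text{ on }I_0 .
\]
\end{lem}

\begin{proof}
Take $\chi_0$ as in Lemma \ref{3.4}, and $\chi\in C_0^\infty(I)$ with
$0\le\chi\le1$ and $\chi=1$ on $\supp\chi_0$.
All changes will be supported in $\supp\chi$, where $\mu$ has a positive
lower bound.
So every $o(1)$ term can be made smaller than $\mu^3$.
We do this at each step before choosing the parameters of the next one.

We apply Lemma \ref{3.4}.
For small $E_0$, we have $a_\nu^4\le J^{-3}\mu^2$ in case (b) as well.
We then apply Lemma \ref{3.3} with $L=J$ and $a=a_\nu$ for each $\nu$.
These applications do not interfere with each other, and $S_0=0$ on
$\supp a_\nu$ in each of them.
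Let $(u_1,\mu_1,\kappa_1,S^*,Q')$ be the result.
Since $4Ja_\nu^2\le4J^{-1/2}\mu$ and $12Ja_\nu^4\le12J^{-2}\mu^2$, for
large $J$ and small $E_0$ we have on $I$
\[
0.99\,\mu\le\mu_1\le\mu,\qquad q=\kappa_1/\mu_1^2\in[0.24,0.39].
\]
In case (b) we use the trivial bound $\Gamma\le CJ$.
Lemma \ref{3.3} (2) then gives
\begin{equation}\label{gain}
\|S^*\|\le CJ^{-9/4}\mu^2+C_J\mu^{21/10},\qquad \|Q'\|\le C_J\mu^3 .
\end{equation}

We next reduce $\mu_1$.
The function $\lambda=\frac14+\sqrt{q-\frac3{16}}$ is smooth on $I$, takes
values in $[0.47,0.7]$, and satisfies
$q-\frac34\lambda^2=\frac14(1-\lambda)^2$.
We apply Lemma \ref{3.3} once more, with $L=\eta=1$, $S_0=S^*$ and
$a=\frac12\chi\sqrt{\lambda\mu_1}$.
This is allowed because $K_1=0$.
We obtain a relaxed solution $(u^*,\mu_2,\kappa^*,S^*,Q'')$ with
\[
\mu_2=(1-\chi^2\lambda)\mu_1,\qquad
\kappa^*=\Big(q-\frac34\chi^4\lambda^2\Big)\mu_1^2,\qquad
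\|Q''\|\le C_J\mu^3 .
\]
Where $\chi=1$, we have $\kappa^*=\mu_2^2/4$.
Elsewhere on $I$, we have $q=1/4$ and $\lambda=1/2$, so that
\[
\frac{\kappa^*}{\mu_2^2}=\frac{1-3\tau^2}{4(1-\tau)^2}
\in\Big[\frac14,\frac38\Big],\qquad
\tau=\frac{\chi^2}2\in\Big[0,\frac12\Big].
\]

Finally, put $\mu^*=\av{\varphi^2}+E-\av{(u^*)^2}$.
By Lemma \ref{3.3} (1), $|\mu^*-\mu_2|\le C\mu^3$.
We replace $\mu_2$ by $\mu^*$ and absorb the difference of the fluxes in
$Q''$.
This gives $Q^*$ with $\|Q^*\|\le C_J\mu^3$.
For small $E_0$, we have \eqref{A1}, the inequalities in the statement,
and $\mu^*\ge\mu/4$.
If $\widehat{S^*}(t,\xi)\neq0$, then $t\in\supp a_\nu$ for exactly one
$\nu$, and $\xi$ is a frequency of the corresponding $S_1$.
By Lemma \ref{3.3} (3) and (4),
\[
\Gamma(u^*,\xi)\le CJ^{-3/4}\mu^{1/2}+C_J\mu .
\]
In this estimate and in \eqref{gain}, the constant $C$ does not depend on
$J$.
Hence \eqref{A2} and \eqref{A3} hold for the new quintuple if we fix $J$
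large and then $E_0$ small.
It is admissible on $\supp\chi$.
\end{proof}

For the positive part of the theorem, we need one inequality.

\begin{lem}\label{3.6}
Let $g\in C_0^\infty(\R)$ be odd and $\xi_0+\xi_1+\xi_2+\xi_3=0$.
Then
\[
\max_j|\xi_j|\cdot\Big|\sum_jg(\xi_j)\Big|
\le\|g''\|_{L^\infty}\Big|\sum_jَ\xi_j^3\Big| .
\]
\end{lem}

\begin{proof}
Put $h_j=\xi_0+\xi_j$ for $j=1,2,3$, and
$\delta_hg(\xi)=g(\xi+h/2)-g(\xi-h/2)$.
The eight numbers $(\pm h_1\pm h_2\pm h_3)/2$ are the numbers $\pm\xi_j$.
For every odd function $g$, this gives
$2\sum_jg(\xi_j)=\delta_{h_1}\delta_{h_2}\delta_{h_3}g(0)$.
In particular $\sum_j\xi_j^3=3h_1h_2h_3$.
We may assume that $|h_3|$ is the largest of the $|h_j|$.
Then $\max_j|\xi_j|\le\frac32|h_3|$ and
$|\sum_jg(\xi_j)|\le|h_1h_2|\,\|g''\|_{L^\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{2.1}]
We begin with (2).
Starting from \eqref{start} and applying Lemma \ref{3.5} repeatedly, we
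construct relaxed solutions $(u_n,\mu_n,\kappa_n,S_n,Q_n)$, $n\ge1$, which
are admissible on increasing compact sets $I_n\supset\{E\ge1/n\}$.
As long as $t\notin I_n$, we have $u_n(t)=U(t)$ and $\mu_n(t)=E(t)$.
At the first index with $t\in I_n$ we have $\mu_n(t)\le2E(t)$, and from
then on $\mu_{n+1}(t)\le\frac35\mu_n(t)$.
Therefore
\begin{equation}\label{sum}
\mu_n\le2E,\qquad \|u_k-u_n\|\le C_J\mu_n^{1/2}\quad(k\ge n).
\end{equation}
In particular $\|u_k-U\|\le C_JE_0^{1/2}\le\rho/2$ after decreasing $E_0$,
so the hypotheses of Lemma \ref{3.5} hold at every step.
For $n\ge k$, we have $\mu_n\le2E_0(3/5)^{n-k}$ on $I_k$ and
$\mu_n\le2/k$ elsewhere.
Hence $\mu_n\to0$ uniformly, and $u_n$ converges to some $u$ in
$C([0,T];A(\T))$ by \eqref{sum}.
By \eqref{A1} and \eqref{A2}, $F_{\mu_n,\kappa_n,S_n}(u_n)+Q_n\to f(u)$
uniformly.
So $u$ is a solution, and $\av{u^2}=\av{\varphi^2}+E$.
We also have $u(t)=U(t)$ whenever $E(t)=0$, which includes $t=0$.
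Since $J$ and $E_0$ do not depend on $T$, the assertion for constant
$\varphi$ follows as well.

We turn to (1).
Let $u$ be a solution.
Its Fourier coefficients are $C^1$ in time, and
\[
\partial_t\widehat u(\xi)=i\xi^3\widehat u(\xi)-i\xi\,\widehat{f(u)}(\xi).
\]
Take a real even $\omega\in C_0^\infty(\R)$ with $\omega(0)=1$.
For $M\ge1$, put $g(\xi)=\xi\,\omega(\xi/M)$ and
$E_M=\sum_\xi\omega(\xi/M)|\widehat u(\xi)|^2$.
Then $\|g''\|_{L^\infty}=O(1/M)$ and
\[
E_M'=2i\sum_\xi g(\xi)\,\widehat u(\xi)\,\widehat{f(u)}(-\xi).
\]
The constant and linear terms of $f$ do not contribute.
By symmetrization, $E_M'$ is a linear combination of the sums
\[
\sum_{\xi_0+\dots+\xi_p=0}\Big(\sum_jg(\xi_j)\Big)\Pi,\qquad
\Pi=\prod_{j=0}^p\widehat u(\xi_j),\qquad p=2,3 .
\]
Let $\Phi=\sum_j\xi_j^3$.
Lemma \ref{3.6} applies to both values of $p$, with $\xi_3=0$ if $p=2$.
It shows that the terms with $\Phi=0$ vanish.
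In the other terms we use
\[
i\Phi\,\Pi=\partial_t\Pi
+i\sum_j\xi_j\,\widehat{f(u)}(\xi_j)\prod_{k\ne j}\widehat u(\xi_k),
\]
integrate in time, and apply Lemma \ref{3.6} again.
Since $u$ and $f(u)$ are bounded in $A(\T)$, we obtain
$E_M(t)-E_M(0)=O(1/M)$.
Letting $M\to\infty$ gives $\av{u(t)^2}=\av{u(0)^2}$.
\end{proof}

\end{document}
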